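\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\partial}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\cyl}{\mathrm{cyl}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}
\newtheorem{conj}[thm]{\sc Conjecture}

\numberwithin{equation}{section}

\title{On the strong Arnold chord conjecture for possibly degenerate convex contact forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

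\begin{document}
\maketitle

\begin{abstract}
The strong Arnold chord conjecture asks for a Reeb chord with distinct endpoints on every closed Legendrian submanifold of the standard contact sphere. We prove it for the boundary of every smooth strictly convex domain in $\R^{2n}$, $n\geq2$, with no assumption on the periodic orbits, on the curvature, or on the Legendrian. For a general convex domain, we show that it can fail only if every minimal periodic orbit can be translated inside the boundary along a symplectic plane, and in $\R^4$ we determine all convex counterexamples. We also give dynamically convex counterexamples for every $n\geq3$.
\end{abstract}

\section{Introduction}

The subject of this paper is the following problem, which goes back to Arnold \cite{Arn86}. Throughout, $n\geq2$, and Legendrian submanifolds are nonempty.

\begin{conj}\label{conj:chord}
Let $\alpha$ be a contact form on the standard contact sphere $(S^{2n-1},\xi_{\mathrm{std}})$. Then each closed Legendrian submanifold has a Reeb chord whose two endpoints are different.
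\end{conj}

A Reeb chord of $\Lambda$ is a Reeb trajectory defined on an interval $[0,\tau]$, $\tau>0$, which starts and ends on $\Lambda$, and $\tau$ is its action. Mohnke \cite{Moh01} proved that a chord always exists, but his chord may be a periodic orbit. For extensions of his theorem to other contact manifolds, see \cite{HT11,HT13,Zho20} and the recent papers \cite{BC26,GZ26,She26}. Conjecture \ref{conj:chord} is known as the strong chord conjecture. It holds for the round sphere by Ziltener \cite{Zil16} and fails for some contact forms by an example of Hutchings \cite[Remark 1.3.(b)]{Kan23}. The question is therefore for which contact forms it holds.

All domains in this paper are compact subsets of $\R^{2n}=\C^n$ with smooth boundary that contain the origin in their interior. The boundary of a starshaped domain $S$ carries the contact form $\alpha=\lambda|_{\p S}$, where $\lambda=\frac12\sum_j(x_jdy_j-y_jdx_j)$, and we put $\omega=d\lambda$. We call a convex domain \emph{strictly convex} if its boundary contains no line segment, and \emph{uniformly convex} if the second fundamental form of its boundary is positive definite. The second, stronger, condition is what is called strict convexity in \cite{Kan23}. We write $\A_{\min}(\p S)$ for the smallest period of a periodic Reeb orbit and call the orbits of this period minimal. They exist by \cite{Rab78,Wei78}. The infimum of the actions of the chords of $\Lambda$ is denoted by $\A_{\min}(\Lambda)$.

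Kang \cite{Kan23} proved the inequality $\A_{\min}(\Lambda)<\A_{\min}(\p C)$, which implies Conjecture \ref{conj:chord}, when $C$ is uniformly convex and its set of minimal orbits has a Morse-Bott component. Building on an idea of Kang and Zhang \cite{KZ24}, who treated domains near dynamically convex toric domains in $\R^4$, Cant \cite{Can26} removed the Morse-Bott hypothesis for $n=2$. This approach through symplectic capacities also gives chord bounds in higher dimensions, but only under a topological condition on $\Lambda$ such as asphericity, see \cite{CM18,KZ24,FL26,Can26}. Cant also observed that a smoothed polydisk can violate the conjecture, so convexity alone is not enough. Our main result removes the Morse-Bott hypothesis in every dimension and replaces uniform convexity by a much weaker condition.

\begin{thm}\label{thm:chord}
Let $C\subset\R^{2n}$ be a strictly convex domain or, more generally, a convex domain whose boundary contains no nonempty open subset of an affine symplectic $2$-plane. Then
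\[
\A_{\min}(\Lambda)<\A_{\min}(\p C)
\]
for every closed Legendrian submanifold $\Lambda\subset\p C$. In particular, Conjecture \ref{conj:chord} holds for $\p C$.
\end{thm}

We deduce this from a statement about arbitrary convex domains $C$. Let $\gamma:\R/T\Z\to\p C$ be a minimal periodic orbit, so that $T=\A_{\min}(\p C)$, and set
\[
K_\gamma:=\{c\in\R^{2n}\mid \gamma(a)+c\in C\text{ for all }a\},\qquad
\Sigma_\gamma:=\{\gamma(a)+c\mid a\in\R/T\Z,\ c\in K_\gamma\}.
\]
The set $K_\gamma$ is compact and convex, and it contains $0$. By Lemma \ref{lem:translates} below, $\gamma+c$ is again a minimal orbit for each $c\in K_\gamma$, and every $x\in\Sigma_\gamma$ can be written uniquely as
\[
x=\gamma(\vartheta(x))+\cc(x),\qquad \vartheta(x)\in\R/T\Z,\quad \cc(x)\in K_\gamma.
\]

\begin{thm}\label{thm:equality}
Let $C\subset\R^{2n}$ be a convex domain, $\gamma$ any minimal periodic orbit on $\p C$, and $\Lambda\subset\p C$ a closed Legendrian submanifold. Then $\A_{\min}(\Lambda)\leq\A_{\min}(\p C)$. If equality holds, then
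\begin{enumerate}[(a)]
\item $\Lambda\cap\Sigma_\gamma$ is nonempty and $\vartheta:\Lambda\cap\Sigma_\gamma\to\R/T\Z$ is not null-homotopic;
\item $\omega$ does not vanish identically on the linear span of $K_\gamma$.
\end{enumerate}
\end{thm}

The non-strict inequality is not new. It is derived in \cite{Kan23} from \cite{Zho20,AK22,Iri22}, and we obtain it again along the way. The content of the theorem is the equality case. In dimension four it leads to a complete answer. There $K_\gamma$ lies in a symplectic plane, and we measure its area with $\omega$.

\begin{thm}\label{thm:four}
Let $C\subset\R^4$ be a convex domain and $\gamma$ any minimal periodic orbit on $\p C$. For a Legendrian knot $\Lambda\subset\p C$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Lambda$ has no Reeb chord with distinct endpoints.
\item $\A_{\min}(\Lambda)=\A_{\min}(\p C)$.
\item $\Lambda\subset\Sigma_\gamma$, and $\cc:\Lambda\to K_\gamma$ is injective.
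\end{enumerate}
Such a knot exists if and only if $K_\gamma$ contains a smooth embedded circle enclosing area $\A_{\min}(\p C)$. Thus Conjecture \ref{conj:chord} holds for $\p C$ if the area of $K_\gamma$ is less than $\A_{\min}(\p C)$, and fails if it is greater.
\end{thm}

A starshaped domain is dynamically convex if every periodic Reeb orbit on its boundary has Conley-Zehnder index at least $n+1$, where the lower semicontinuous extension of the index is used for degenerate orbits. Uniformly convex domains have this property \cite{HWZ98}. It is remarked in \cite{Kan23} that the proof given there does not appear to extend to dynamically convex domains. We show that for $n\geq3$ the conclusion itself fails.

\begin{thm}\label{thm:dyn}
For every $n\geq3$ there are dynamically convex toric domains $S\subset\R^{2n}$, arbitrarily $C^0$-close to a round ball, such that $\p S$ contains a Legendrian torus with no Reeb chord with distinct endpoints.
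\end{thm}

The proof of Theorem \ref{thm:equality} uses only holomorphic disks with boundary on closed Lagrangian submanifolds. No curve is asymptotic to a periodic orbit, and this is why no nondegeneracy is needed. For a strictly convex domain, the argument has three steps.

\begin{enumerate}[(1)]
\item Suppose that $\Lambda$ has no chord shorter than $T=\A_{\min}(\p C)$. Mohnke's construction \cite{Moh01} gives Lagrangian submanifolds $L\cong\Lambda\times S^1$ in $C$ whose circles $\{q\}\times S^1$ have action $A$ arbitrarily close to $T$. In Section \ref{sec:lag} we note that, for a suitable almost complex structure, the boundary of any holomorphic disk on $L$ stays in one of these circles.
\item In Section \ref{sec:disks} we run Gromov's argument \cite{Gro85} with an inhomogeneous term built from $\gamma$. Convexity gives an energy estimate which forces bubbling. By Step 1, bubbles cannot move a marked point from one circle to another. So for every $q\in\Lambda$ we find a solution of energy at most $T-A$ whose marked point lies on $\{q\}\times S^1$.
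\item In Section \ref{sec:limit} we let $A\to T$. The boundary loops of the solutions converge to $\gamma$. If the base point of $\gamma$ is chosen off $\Lambda$, then the marked points converge as well. Hence $q$ lies on $\gamma$, which cannot be true for every $q\in\Lambda$.
\end{enumerate}

The idea of placing the base point of $\gamma$ off $\Lambda$ is taken from \cite{Kan23}. The energy estimate in Step 2 is a variant of the test-loop computation by which one bounds the capacity of a convex domain by the action of a closed characteristic, see \cite{HZ94,AK22}. Bounds for the area of holomorphic disks in terms of capacities go back to \cite{Che98,Her04}. Theorem \ref{thm:dyn} uses the mechanism of Hutchings' example, combined with a corrugation that avoids orbits of low index.

\begin{rem}\label{rem:intro}
We comment on the sharpness of these results.
\begin{enumerate}[(a)]
\item No constant smaller than $1$ bounds $\A_{\min}(\Lambda)/\A_{\min}(\p C)$ for all strictly convex $C$, by the ellipsoids in \cite[Remark 1.3.(a)]{Kan23}.
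\item The hypothesis of Theorem \ref{thm:chord} cannot be dropped in any dimension, as the following version of Cant's example \cite{Can26} shows. Let $\chi:[0,\infty)\to[0,\infty)$ be smooth and convex with $\chi^{-1}(0)=[0,n]$, and let
\[
C=\big\{\pi|z_1|^2+\chi(\pi|z_2|^2+\dots+\pi|z_n|^2)\leq1\big\}.
\]
On the torus $\{\pi|z_1|^2=\dots=\pi|z_n|^2=1\}$ the Reeb flow rotates only $z_1$. Hence all chords of the Legendrian subtorus $\{\sum_j\arg z_j=0\}$ are closed.
\item The gap in Theorem \ref{thm:chord} may depend on $\Lambda$. For uniformly convex domains in $\R^4$, a gap independent of $\Lambda$ is obtained in \cite{Can26}. We do not know whether such a gap exists in higher dimensions. We also leave open whether Conjecture \ref{conj:chord} holds for all dynamically convex domains in $\R^4$.
\end{enumerate}
\end{rem}

\section{Preliminaries}

In this section $C\subset\R^{2n}$ is a convex domain, $R$ and $\phi^t$ are the Reeb vector field and the Reeb flow on $\p C$, and $\xi=\ker\alpha$. We fix a minimal periodic orbit $\gamma$, of period $T$, and a closed Legendrian submanifold $\Lambda\subset\p C$. We abbreviate $K=K_\gamma$ and $\Sigma=\Sigma_\gamma$.

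\subsection{Translates of a minimal orbit}

Let $r:\R^{2n}\to[0,\infty)$ be the positively $2$-homogeneous function with $r=1$ on $\p C$. The map $(r,x)\mapsto\sqrt r\,x$ identifies $(0,\infty)\times\p C$ with $\R^{2n}\setminus\{0\}$, and $\lambda=r\alpha$ under this identification. Along $\p C$ we have $\omega(\cdot,R)=dr$. Since $dr_x(x)=2$ for $x\in\p C$, convexity gives
\begin{equation}\label{eq:support}
\omega(y,R(x))=dr_x(y)\leq2\qquad\forall x\in\p C,\ y\in C,
\end{equation}
with equality exactly when $y$ lies in the affine tangent hyperplane of $\p C$ at $x$. Recall also that $\lambda_x=\frac12\omega(x,\cdot)$.

\begin{lem}\label{lem:translates}
Let $P$ be the linear span of $K$, and define $g:P\to\R$ by $g(c)=\frac12\omega(\gamma(0),c)$.
\begin{enumerate}[(a)]
\item We have $\omega(c,\dot\gamma(a))=0$ for all $c\in P$ and all $a$. Moreover, $P$ is contained in a symplectic subspace of dimension $2n-2$.
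\item For every $c\in K$, the loop $\gamma+c$ is a Reeb orbit on $\p C$.
\item The map $(a,c)\mapsto\gamma(a)+c$ sends a neighborhood of $\R/T\Z\times K$ in $\R/T\Z\times P$ diffeomorphically onto a submanifold $\widehat\Sigma\subset\R^{2n}$. If $(\vartheta,\cc)$ denotes the inverse map, then
\begin{equation}\label{eq:lambda_Sigma}
\lambda|_{\widehat\Sigma}=d\vartheta+d(g\circ\cc)+\cc^*\lambda.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $c\in K$. By \eqref{eq:support}, $\omega(c,\dot\gamma(a))=dr_{\gamma(a)}(\gamma(a)+c)-2\leq0$. The integral of this function over $\R/T\Z$ is zero, so the function vanishes. Next, $\int_0^T\omega(\gamma-\gamma(0),\dot\gamma)\,da=2T\neq0$. Hence the span of the vectors $\dot\gamma(a)$ is not isotropic. It therefore contains a symplectic plane, and $P$ lies in the symplectic complement of this plane.

(b) By (a), the point $\gamma(a)+c\in C$ lies in the supporting hyperplane of $C$ at $\gamma(a)$. So it belongs to $\p C$, and this hyperplane is tangent to $\p C$ there too. The covectors $dr_{\gamma(a)}$ and $dr_{\gamma(a)+c}$ have the same kernel and both take the value $2$ on $\gamma(a)+c$. They are thus equal, and $R(\gamma(a)+c)=\dot\gamma(a)$.

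(c) Suppose that $\gamma(a)+c=\gamma(a')+c'$ with $c,c'\in K$. By (b), $\gamma(a+t)+c=\gamma(a'+t)+c'$ for all $t$. Averaging over $t$ gives $c=c'$, and then $a=a'$ because a minimal orbit is embedded. Differentiating $\phi^t(\gamma(a)+sc)=\gamma(a+t)+sc$ at $s=0^+$, we see that $d\phi^t_{\gamma(a)}$ is the identity on $K$, and hence on $P$. If $\dot\gamma(a)$ belonged to $P$, then $\dot\gamma(a+t)=d\phi^t\dot\gamma(a)=\dot\gamma(a)$ for all $t$, which is impossible for a closed orbit. So our map is an immersion that is injective on the compact set $\R/T\Z\times K$, and it embeds a neighborhood of this set. Finally, (a) implies that $\omega(\gamma(a),\dot c)$ is independent of $a$ for $\dot c\in P$, and that
\[
\tfrac12\omega\big(\gamma(a)+c,\ \dot a\,\dot\gamma(a)+\dot c\big)=\dot a+\tfrac12\omega(\gamma(0),\dot c)+\tfrac12\omega(c,\dot c).
\]
This is \eqref{eq:lambda_Sigma}.
\end{proof}

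\subsection{Mohnke's Lagrangians and their holomorphic disks}\label{sec:lag}

Consider the map
\[
\Phi:\Lambda\times\R\times(0,\infty)\to\R^{2n},\qquad \Phi(q,a,s)=\sqrt s\,\phi^a(q).
\]
It is an immersion with $\Phi^*\alpha=da$ and $\Phi^*\lambda=s\,da$. Let $0<\tau<\A_{\min}(\Lambda)$ and $0<\delta<1$. Then $\Phi$ is injective on $\Lambda\times[0,\tau]\times(0,\infty)$. For a smooth embedded circle $\Gamma\subset[0,\tau]\times[\delta,1]$ enclosing area $A$, the set
\[
L:=\Phi(\Lambda\times\Gamma)\subset C
\]
is a closed embedded Lagrangian submanifold, as in \cite{Moh01}. It is the disjoint union of the circles $L_q:=\Phi(\{q\}\times\Gamma)$, $q\in\Lambda$, which we call leaves. The integral of $\lambda$ over any loop in $L$ belongs to $A\Z$, and $\alpha|_L$ is exact.

Let $J_{\cyl}$ be an $\omega$-compatible almost complex structure on $\R^{2n}\setminus\{0\}$ that is invariant under dilations, preserves $\xi$, and maps $r\p_r$ to $R$. Fix an $\omega$-compatible almost complex structure $J_1$ on $\R^{2n}$ that equals $J_{\cyl}$ on $\{1/2\leq r\leq2\}$ and equals the standard structure $i$ outside a ball $\{|x|<R_0\}$ containing $C$. We view these structures as matrix-valued functions and define
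\[
J(x)=J_\delta(x):=\begin{cases}
J_1(x/\sqrt\delta) & r(x)\leq\delta,\\
J_{\cyl}(x) & \delta\leq r(x)\leq1,\\
J_1(x) & r(x)\geq1.
\end{cases}
\]
Then $J=J_{\cyl}$ on $\{\delta/2\leq r\leq2\}$. All values of $J_\delta$ are values of $J_1$, so there is a constant $\kappa$, independent of $\delta$, with
\begin{equation}\label{eq:kappa}
|X|^2\leq\kappa\,\omega(X,J_\delta(x)X)\qquad\forall x,X\in\R^{2n}.
\end{equation}
We write $D\subset\C$ for the closed unit disk and $\p_1,\p_2$ for its coordinate derivatives.

\begin{lem}\label{lem:leaf}
If $f:(D,\p D)\to(\R^{2n},L)$ is $J$-holomorphic, then $f(\p D)$ is contained in a single leaf. If $f$ is nonconstant, then $\int_Df^*\omega\geq A$.
\end{lem}

\begin{proof}
The second claim holds because the area is positive and lies in $A\Z$. For the first, choose a smooth nondecreasing function $\chi:(0,\infty)\to(0,\infty)$ with $\chi(r)=r/\delta$ for $r\leq\delta/2$, $\chi=1$ on $[\delta,1]$, and $\chi(r)=r$ for $r\geq2$. The form $\beta=\chi(r)\alpha$ extends smoothly over the origin. Outside $\{\delta/2\leq r\leq2\}$, its differential is a positive multiple of $\omega$. Inside this region, $d\beta=\chi'dr\wedge\alpha+\chi\,d\alpha$, and both terms are nonnegative on complex lines. Therefore $f^*d\beta\geq0$ pointwise. On the other hand,
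\[
\int_Df^*d\beta=\int_{\p D}f^*\alpha=0,
\]
since $\alpha|_L$ is exact. So $f^*d\beta$ vanishes identically. At points of $\p D$ this means that the $\xi$-component of $df$ is zero. If we write $f(e^{it})=\Phi(q(t),a(t),s(t))$, then the $\xi$-component of the derivative of this loop is $d\phi^{a(t)}\dot q(t)$. Hence $q(t)$ is constant.
\end{proof}

\subsection{Disks driven by a periodic orbit}\label{sec:disks}

Fix a smooth nondecreasing function $\sigma:\R\to\R$ that vanishes near $0$ and satisfies $\sigma(t+1)=\sigma(t)+T$. Choose maps $W_\theta:D\to\R^{2n}$, smooth in $(\theta,z)\in\R/T\Z\times D$, such that
\begin{enumerate}[(W1)]
\item $W_\theta(e^{2\pi it})=\gamma(\theta-\sigma(t))$;
\item $W_\theta\equiv\gamma(\theta)$ on $U:=\{z\in D\mid|z-1|\leq\epsilon\}$, for some fixed $\epsilon\in(0,1)$;
\item $\int_DW_\theta=0$.
\end{enumerate}
To obtain them, extend the loop $\gamma(\theta-\sigma)-\gamma(\theta)$ radially with a cutoff, add the constant $\gamma(\theta)$, and correct the mean by a bump function supported near the center of $D$. These choices do not depend on $L$.

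Let $\Theta:\R^{2n}\to\R$ be a smooth function. For a map $u:D\to\R^{2n}$, let $\bar u$ be its mean value over $D$. We study pairs $(\rho,u)$, with $\rho\in[0,3]$ and $u:(D,\p D)\to(\R^{2n},L)$, that solve
\begin{equation}\label{eq:CR}
\p_1v+J(u)\p_2v=0,\qquad\text{where}\quad v:=u-\rho W_{\Theta(\bar u)}.
\end{equation}
The function $\Theta$ selects the base point of $\gamma$. For strictly convex domains a constant $\Theta$ would suffice. The energy of a solution is $E(v):=\int_Dv^*\omega$. Since $\p_2v=J(u)\p_1v$, the form $v^*\omega$ is pointwise nonnegative, and \eqref{eq:kappa} gives
\begin{equation}\label{eq:dirichlet}
\int_D\big(|\p_1v|^2+|\p_2v|^2\big)\leq2\kappa E(v).
\end{equation}

\begin{lem}\label{lem:energy}
Every smooth solution of \eqref{eq:CR} satisfies
\begin{equation}\label{eq:energy}
E(v)+T(1-\rho)^2\leq T+\int_{\p D}u^*\lambda.
\end{equation}
Moreover, $\sup_D|u|$ is bounded by a constant independent of $u$, $\rho$, $L$, and $\delta$.
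\end{lem}

\begin{proof}
Parametrize $\p D$ by $t\in\R/\Z$, and let $w$ be the boundary loop of $W_{\Theta(\bar u)}$. Then $\dot w=-\dot\sigma R(w)$ and $\int w^*\lambda=-T$. Stokes' theorem and an integration by parts give
\begin{align*}
E(v)&=\frac12\int_0^1\omega(u-\rho w,\dot u-\rho\dot w)\,dt\\
&=\int_{\p D}u^*\lambda+\rho\int_0^1\omega(u,R(w))\,\dot\sigma\,dt-\rho^2T.
\end{align*}
Since $u(\p D)\subset L\subset C$, the middle term is at most $2\rho T$ by \eqref{eq:support}. This proves \eqref{eq:energy}.

Let $R_1=R_0+3\max_{\theta,z}|W_\theta(z)|$. We have $|v|\leq R_1$ on $\p D$. On the open set $\{|v|>R_1\}$ we have $|u|>R_0$, so $v$ is holomorphic there in the usual sense. The maximum principle yields $|v|\leq R_1$ on $D$.
\end{proof}

The next proposition is the analytic core of the paper. Its proof uses the Fredholm theory and the elliptic regularity for Cauchy-Riemann equations with Lagrangian boundary conditions \cite[Appendices B and C]{MS12}, and Gromov's compactness theorem in the following form \cite{Gro85,Fra08,FZ15}. Consider disks with one boundary marked point and with boundary on a closed Lagrangian submanifold. Assume that they are holomorphic for a $C^\infty$-convergent sequence of tame almost complex structures with tame limit, have bounded area, and stay in a compact set. Then a subsequence converges to a stable disk with one boundary marked point. The relative homology class and the value at the marked point pass to the limit.

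\begin{prop}\label{prop:disk}
For every $q\in\Lambda$ there is a smooth solution $(\rho,u)$ of \eqref{eq:CR} such that
\[
u(1)\in L_q,\qquad E(v)+T(1-\rho)^2\leq T-A.
\]
\end{prop}

\begin{proof}
Pick $p\in L_q$. In the Banach manifold of $W^{1,4}$-maps $(D,\p D,1)\to(\R^{2n},L,p)$, let $\BB$ be the connected component of the constant map. The left-hand side of \eqref{eq:CR} defines a smooth map
\[
\FF:[0,3]\times\BB\to L^4(D,\R^{2n}).
\]
The differential of $\FF(\rho,\cdot)$ is a Cauchy-Riemann operator plus a compact operator. Indeed, the dependence on $\bar u$ only adds a term of finite rank. The Maslov index on $\BB$ is zero and the condition $u(1)=p$ has codimension $n$, so $\FF(\rho,\cdot)$ is Fredholm of index $0$.

Let $\MM=\FF^{-1}(0)$. Its elements are smooth, and they satisfy $\int_{\p D}u^*\lambda=0$ because $u|_{\p D}$ is contractible in $L$. By \eqref{eq:energy}, $\rho\leq2$ on $\MM$. For $\rho=0$ the energy vanishes, so the constant map $p$ is the only solution. The differential of $\FF(0,\cdot)$ there is $\p_1+J(p)\p_2$, acting on maps that send $\p D$ to $T_pL$ and $1$ to $0$. This operator is injective and of index $0$, hence invertible.

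We claim that $\MM$ is not compact. Suppose that it is. Fredholm maps are locally proper, so $\MM$ has an open neighborhood $\UU\subset[0,3)\times\BB$ on whose closure $\FF$ is proper. For every sufficiently small $\eta\in L^4$, the set $\FF^{-1}(\eta)\cap\UU$ is then compact. By properness and the inverse function theorem, it has exactly one point with $\rho=0$. By the Sard-Smale theorem \cite{Sma65}, we may take $\eta$ to be a regular value of both $\FF$ and $\FF(0,\cdot)$. We obtain a compact one-manifold with exactly one boundary point, which is absurd.

So there is a sequence $(\rho_k,u_k)\in\MM$ with no convergent subsequence. By Lemma \ref{lem:energy} the maps $u_k$ are uniformly bounded, and we may assume that $\rho_k\to\rho$ and $\theta_k:=\Theta(\bar u_k)\to\theta$. The graph of $u_k$ is holomorphic for the almost complex structure
\[
(\zeta,X)\mapsto\big(i\zeta,\ J(X-\rho_k\,dW_{\theta_k}\zeta)+\rho_k\,dW_{\theta_k}(i\zeta)\big)
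\]
on $D\times\R^{2n}$, which we extend to $\C\times\R^{2n}$ by extending $W$ with compact support. These structures converge in $C^\infty$. For a large constant $N$, they and their limit are tamed by $N\omega_{\C}\oplus\omega$. The graphs have boundary on the Lagrangian submanifold $\p D\times L$, and their area is $N\pi$.

We apply Gromov's compactness theorem with the marked point $z=1$. The projection to $\C$ is holomorphic, and it maps each graph onto $D$ with degree one. So one component of the limit is the graph of a smooth map $u:(D,\p D)\to(\R^{2n},L)$, and all other components lie in fibers, where they are $J$-holomorphic. As $\omega$ is exact, there are no spheres. The other components therefore form trees of disks with boundary on $L$, attached to each other and to the graph at boundary points. At least one of these disks is nonconstant, since otherwise a subsequence of $u_k$ would converge in $C^\infty$.

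The maps $u_k$ are uniformly bounded and converge to $u$ away from finitely many points. Hence $\bar u_k\to\bar u$, so $\theta=\Theta(\bar u)$ and $(\rho,u)$ solves \eqref{eq:CR}. The total $\omega$-area of the limit is zero, and Lemma \ref{lem:leaf} gives $\int_{\p D}u^*\lambda\leq-A$. Together with \eqref{eq:energy}, this is the asserted estimate.

It remains to locate $u(1)$. The marked point of the limit is mapped to $(1,p)$. If it lies on the graph, then $u(1)=p$. Otherwise it lies on the boundary of a disk in the tree attached at $z=1$. Then $p$ is joined to $u(1)$ by the boundaries of a chain of $J$-holomorphic disks. Each of these boundaries lies in one leaf by Lemma \ref{lem:leaf}, and different leaves are disjoint. In both cases $u(1)\in L_q$.
\end{proof}

\begin{cor}\label{cor:nonstrict}
We have $\A_{\min}(\Lambda)\leq T$.
\end{cor}

\begin{proof}
Otherwise we can choose $\tau>T$, and then $\delta$ and $\Gamma$ with $A>T$. This contradicts the estimate in Proposition \ref{prop:disk}, whose left-hand side is nonnegative.
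\end{proof}

\section{Proofs of theorems}

\subsection{Proof of Theorems \ref{thm:chord} and \ref{thm:equality}}\label{sec:limit}

We keep the notation of the previous section. In view of Corollary \ref{cor:nonstrict}, we have to analyze the case $\A_{\min}(\Lambda)=T$.

\begin{prop}\label{prop:alternative}
Assume that $\A_{\min}(\Lambda)=T$. For every smooth function $\Theta:\R^{2n}\to\R$ and every $q\in\Lambda$, there is $c\in K$ such that $\gamma(\Theta(c))+c\in\Lambda$ or $q$ lies on the orbit $\gamma+c$.
\end{prop}

\begin{proof}
For large $k$, let $\delta_k=1/k$ and $\tau_k=T(1-1/k)$. Let $\Gamma_k$ be the boundary of the rectangle $[0,\tau_k]\times[\delta_k,1]$, with the corners rounded inwards within distance $1/k$ of the vertices. The enclosed areas $A_k$ tend to $T$. Let $L^k$ be the associated Lagrangian submanifolds, and let $(\rho_k,u_k)$ be the solutions that Proposition \ref{prop:disk} provides for $q$, $L^k$, and $J_{\delta_k}$. Put $\theta_k=\Theta(\bar u_k)$ and $v_k=u_k-\rho_kW_{\theta_k}$. Then
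\[
E(v_k)\to0,\qquad\rho_k\to1,\qquad u_k(1)\in L^k_q.
\]

By (W3), the mean value of $v_k$ is $\bar u_k$. By Lemma \ref{lem:energy}, we may assume that $\bar u_k$ converges to some $c\in\R^{2n}$, so that $\theta_k\to\theta:=\Theta(c)$. The estimate \eqref{eq:dirichlet} and the Poincar\'e inequality give $v_k\to c$ in $W^{1,2}(D)$, that is,
\begin{equation}\label{eq:W12}
u_k\to W_\theta+c\quad\text{in }W^{1,2}(D).
\end{equation}
The boundary values then converge in $L^2(\p D)$. Since $u_k(\p D)\subset C$ and $C$ is closed, $W_\theta+c$ maps $\p D$ into $C$. By (W1), this says that $c\in K$.

Set $x:=\gamma(\theta)+c\in\p C$, and assume that $x\notin\Lambda$. We claim that
\begin{equation}\label{eq:marked}
u_k(1)\to x.
\end{equation}
This will finish the proof. Indeed, $u_k(1)=\sqrt{s_k}\,\phi^{a_k}(q)$ with $a_k\in[0,T]$, so \eqref{eq:marked} gives $x=\phi^a(q)$ for some $a$. By Lemma \ref{lem:translates}.(b), $q$ then lies on $\gamma+c$.

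To prove \eqref{eq:marked}, we first check that the data near $x$ do not depend on $k$. Since $\phi^T(x)=x$, the point $x$ lies neither on $\Lambda$ nor on $\phi^T(\Lambda)$. So there is $\eta\in(0,T/2)$ such that, for every sufficiently small $d>0$, the closed ball $B$ of radius $4d$ about $x$ is contained in $\{1/2<r<2\}$ and is disjoint from
\[
\Phi\big(\Lambda\times([0,\eta]\cup[T-\eta,T])\times(0,\infty)\big).
\]
The set $Q:=\Phi(\Lambda\times[\eta,T-\eta]\times\{1\})$ is a compact embedded Lagrangian submanifold, because $\Lambda$ has no chord shorter than $T$, and its boundary is disjoint from $B$. For all large $k$,
\[
L^k\cap B=Q\cap B,\qquad J_{\delta_k}|_B=J_{\cyl}|_B.
\]
The monotonicity lemma with Lagrangian boundary conditions, see \cite[Proposition 4.7.2]{Sik94} and also \cite{CEL10}, therefore provides a constant $\hbar>0$, independent of $k$, with the following property. Let $y\in Q$ satisfy $|y-x|=2d$, and let $f:S\to\R^{2n}$ be a nonconstant $J_{\delta_k}$-holomorphic map from a compact connected surface with corners. If $y\in f(\p S)$ and all points of $f(\p S)$ within distance $d$ of $y$ lie on $Q$, then $\int_Sf^*\omega\geq\hbar$.

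By (W2), $u_k-v_k$ is constant on $U$. Hence $u_k|_U$ is $J_{\delta_k}$-holomorphic, with area at most $E(v_k)$. By \eqref{eq:W12}, $u_k\to x$ in $W^{1,2}(U)$. Fubini's theorem gives radii $\epsilon_k\in(\epsilon/2,\epsilon)$ such that the $W^{1,2}$-norm of $u_k-x$ on the arc
\[
I_k:=\{z\in D\mid|z-1|=\epsilon_k\}
\]
tends to zero. In particular, $\max_{I_k}|u_k-x|\to0$.

Suppose that $|u_k(1)-x|\geq2d$ for infinitely many $k$, and let $S_k=\{z\in D\mid|z-1|\leq\epsilon_k\}$. The arc $S_k\cap\p D$ contains $1$ and the endpoints of $I_k$. For large such $k$, it therefore contains a point whose image $y_k$ under $u_k$ has distance exactly $2d$ from $x$. This image lies on $L^k\cap B\subset Q$. The set $u_k(I_k)$ has distance greater than $d$ from $y_k$, and $u_k$ maps the rest of $\p S_k$ to $L^k$. The monotonicity lemma gives
\[
\hbar\leq\int_{S_k}u_k^*\omega\leq E(v_k),
\]
contradicting $E(v_k)\to0$. Thus $|u_k(1)-x|<2d$ for all large $k$. Since $d$ can be taken arbitrarily small, \eqref{eq:marked} follows.
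\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
The inequality is Corollary \ref{cor:nonstrict}. Assume that $\A_{\min}(\Lambda)=T$, and consider the compact set $Z:=\Lambda\cap\Sigma$. Two different points on the same orbit $\gamma+c$ are joined by a Reeb trajectory of action less than $T$. Hence $\cc|_Z$ is injective, and it is a homeomorphism onto its image.

(a) Suppose that $Z$ is empty or that $\vartheta|_Z$ is null-homotopic. Then $\vartheta|_Z$ has a continuous lift $\tilde\vartheta:Z\to\R$. By the Tietze extension theorem and smooth approximation, there is a smooth function $\Theta:\R^{2n}\to\R$ with
\[
T/4<\Theta(\cc(z))-\tilde\vartheta(z)<3T/4\qquad\forall z\in Z.
\]
No $c\in K$ satisfies $\gamma(\Theta(c))+c\in\Lambda$, since this would be a point $z\in Z$ with $\cc(z)=c$ and $\tilde\vartheta(z)\equiv\Theta(c)$ modulo $T$. By Proposition \ref{prop:alternative}, every $q\in\Lambda$ therefore lies in $\Sigma$. So $Z=\Lambda$.

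By Lemma \ref{lem:translates}.(c), the maps $\cc$ and $\tilde\vartheta$ are smooth on $\Lambda$. As $\lambda|_\Lambda=0$, formula \eqref{eq:lambda_Sigma} becomes
\[
\cc^*\lambda=-d(\tilde\vartheta+g\circ\cc)\quad\text{on }\Lambda.
\]
In particular, a vector $X\in T\Lambda$ with $d\cc(X)=0$ also has $d\vartheta(X)=0$, and so $X=0$. Thus $\cc|_\Lambda$ is an embedding. By Lemma \ref{lem:translates}.(a), its image is a closed exact Lagrangian submanifold of a symplectic vector space of dimension $2n-2\geq2$. No such submanifold exists, by Gromov's theorem \cite{Gro85}.

(b) Suppose that $\omega|_P=0$. Then $\lambda|_P=0$, and \eqref{eq:lambda_Sigma} reads $\lambda|_{\widehat\Sigma}=dh$ for the function $h:=\vartheta+g\circ\cc:\widehat\Sigma\to\R/T\Z$. Extend $h$ to a tubular neighborhood of $\widehat\Sigma$ by setting $h(x+\nu)=h(x)+\lambda_x(\nu)$ for small vectors $\nu$ normal to $\widehat\Sigma$ at $x$. Then $dh_x=\lambda_x$ on all of $\R^{2n}$ for every $x\in\widehat\Sigma$. The restriction of $h$ to $\Lambda$ is defined and smooth near $Z$, and every point of $Z$ is a critical point of it. By Sard's theorem, $h|_Z$ is not surjective, so it is null-homotopic. Since $g\circ\cc$ is real-valued, $\vartheta|_Z$ is null-homotopic as well. This contradicts (a).
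\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chord}]
If the strict inequality fails, then $P$ contains a symplectic $2$-plane by Theorem \ref{thm:equality}. The convex set $K$ contains $0$ and spans $P$, so it has nonempty interior in $P$. Hence $\gamma(0)+K\subset\p C$ contains a nonempty open subset of an affine symplectic $2$-plane, contrary to the hypothesis. Finally, a chord with equal endpoints is a periodic orbit, so a chord of action less than $\A_{\min}(\p C)$ has distinct endpoints.
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}}

If (i) holds, then every chord of $\Lambda$ is a periodic orbit. So $\A_{\min}(\Lambda)\geq T$, and (ii) follows from Corollary \ref{cor:nonstrict}.

Assume (ii). A proper closed subset of a circle is homeomorphic to a compact subset of $\R$, and every continuous map from such a set to $\R/T\Z$ is null-homotopic. By Theorem \ref{thm:equality}.(a), the set $\Lambda\cap\Sigma$ must therefore be all of $\Lambda$. The map $\cc|_\Lambda$ is injective because $\Lambda$ has no chord shorter than $T$. This proves (iii).

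The set $\Sigma$ is invariant under the Reeb flow, and $\cc$ is constant along the orbits in it. So (iii) implies (i).

If $\Lambda$ satisfies (iii), then \eqref{eq:lambda_Sigma} shows, as in the proof of Theorem \ref{thm:equality}, that $\cc|_\Lambda$ is an embedding. It also gives
\[
\int_\Lambda\cc^*\lambda=-\int_\Lambda d\vartheta\in T\Z.
\]
By Lemma \ref{lem:translates}.(a), $K$ lies in a symplectic plane. Thus $\cc(\Lambda)$ encloses an area that is a positive multiple of $T$. Since $K$ is convex and contains $0$, a rescaled copy of this circle lies in $K$ and encloses area exactly $T$.

Conversely, let $c:S^1\to K$ be a smooth embedded circle enclosing area $T$. The one-form $-c^*\lambda-d(g\circ c)$ has integral $\pm T$, so it is the differential of a map $a:S^1\to\R/T\Z$. By \eqref{eq:lambda_Sigma}, the loop $\gamma\circ a+c$ is a Legendrian knot, and it satisfies (iii).

For the last assertion, note that a compact convex planar set of area greater than $T$ contains a smooth embedded circle enclosing area $T$, while one of area less than $T$ does not. Note also that a Legendrian link has a chord with distinct endpoints as soon as one of its components does. \qed

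\subsection{Proof of Theorem \ref{thm:dyn}}

Let $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$. For $y\in\R^n$, we write $\mathsf s(y)=y_1+\dots+y_n$. Let $h:\R^n_{\geq0}\setminus\{0\}\to(0,\infty)$ be smooth and positively $1$-homogeneous. Then $S=\{h\circ\mu\leq1\}$, with the origin included, is a starshaped toric domain. The Reeb flow on $\p S$ is the restriction of the Hamiltonian flow
\begin{equation}\label{eq:toric}
z\mapsto\big(e^{2\pi it\,\p_jh(\mu(z))}z_j\big)_{j=1}^n.
\end{equation}
We first give a criterion for dynamical convexity. Define
\[
Y:=\big\{y\in\R^n\ \big|\ \mathsf s(y)>0,\text{ and $y$ is not a positive multiple of any }k\in\Z^n\text{ with }\mathsf s(k)<n\big\}.
\]
This set is open, because the excluded rays meet the hyperplane $\{\mathsf s=1\}$ in the closed discrete set $\bigcup_{l=1}^{n-1}\frac1l\Z^n\cap\{\mathsf s=1\}$.

\begin{lem}\label{lem:criterion}
Assume that $h$ agrees with a linear function $\langle b,\cdot\rangle$, $b\in\R^n_{>0}$, near $\p\R^n_{\geq0}\setminus\{0\}$, and that $\nabla h(x)\in Y$ for all $x\in\R^n_{>0}$. Then $S$ is dynamically convex.
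\end{lem}

\begin{proof}
Near an orbit on which some coordinate $z_j$ vanishes, $\p S$ coincides with the boundary of an ellipsoid. Such an orbit has index at least $n+1$, since ellipsoids are dynamically convex.

Now consider an orbit of period $\tau$ through a point $z$ with $x=\mu(z)\in\R^n_{>0}$. Then $k:=\tau\nabla h(x)\in\Z^n$, and $\nabla h(x)\in Y$ implies $\mathsf s(k)\geq n$. The linearization of \eqref{eq:toric} at $z$ is
\[
\mathrm{diag}\big(e^{2\pi itk_j/\tau}\big)\circ(I+tN),\qquad (N\zeta)_j=2\pi iz_j\sum_l\p_j\p_lh(x)\,d\mu_l(\zeta).
\]
We have $d\mu\circ N=0$, and so $N^2=0$. For $t\in[0,\tau]$, the first factor is a loop of Maslov index $\mathsf s(k)$ and the second factor is a path of unipotent matrices. The mean index of the product is therefore $2\mathsf s(k)$.

The linearized flow preserves the contact distribution. It also preserves the global frame of its symplectic complement formed by the radial and Reeb vector fields. Hence the mean index on the contact distribution is $2\mathsf s(k)$ as well. For a path in $\mathrm{Sp}(2n-2)$, the lower semicontinuous Conley-Zehnder index differs from the mean index by at most $n-1$, see \cite{SZ92}. We conclude that $\CZ\geq2n-(n-1)=n+1$.
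\end{proof}

Let $n\geq3$, and set
\[
m=(2,1,\dots,1),\qquad\nu=(1-n,\,2n-1,\,0,\dots,0).
\]
These are primitive integer vectors with $\langle m,\nu\rangle=1$ and $\mathsf s(\nu)=n$. Choose $b\in\R^n_{>0}$, as close to $(1,\dots,1)$ as we wish, with entries that are linearly independent over $\Q$. Put $e=\langle b,m\rangle\nu-b$, so that $\langle e,m\rangle=0$.

We claim that, for small $\eta>0$, the segment
\[
I:=\{b+te\mid-\eta\leq t\leq1\}
\]
is contained in $Y$. The function $\mathsf s$ is positive at $t=0$ and at $t=1$, and hence on $I$ if $\eta$ is small. The endpoint $b+e$ is a positive multiple of the primitive vector $\nu$, so it belongs to $Y$. Suppose that $b+te=(1-t)b+t\langle b,m\rangle\nu$ is a multiple of an integer vector $k$ for some $t\neq1$. Then $b$ lies in the span of $k$ and $\nu$. Since $n\geq3$, this span is orthogonal to a nonzero integer vector, which contradicts the choice of $b$. This proves the claim.

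Choose a smooth compactly supported function $\psi:\R\to\R$ with $\psi(0)=0$, $\psi'(0)=1$, and $-\eta\leq\psi'\leq1$. Choose also a smooth compactly supported function $\chi$ on the open simplex $\R^n_{>0}\cap\{\mathsf s=1\}$, with values in $[0,1]$, that equals $1$ near $m/\mathsf s(m)$. For small $\epsilon>0$, define
\[
h(x):=\langle b,x\rangle+\epsilon\,\mathsf s(x)\,\chi\Big(\frac x{\mathsf s(x)}\Big)\,\psi\Big(\frac{\langle e,x\rangle}{\epsilon\,\mathsf s(x)}\Big).
\]
This function is positive, $1$-homogeneous, and linear near $\p\R^n_{\geq0}\setminus\{0\}$. As $\epsilon\to0$, the domain $S$ converges in the $C^0$ sense to the ellipsoid defined by $b$. With the arguments of $\chi$ and $\psi$ suppressed, we have
\[
\nabla h(x)=b+\chi\psi'\cdot\Big(e-\frac{\langle e,x\rangle}{\mathsf s(x)}(1,\dots,1)\Big)+\epsilon\,\psi\cdot\nabla\big(\mathsf s\,\chi\big)(x).
\]
The vector $\nabla(\mathsf s\,\chi)$ is $0$-homogeneous and hence bounded, and $\langle e,x\rangle/\mathsf s(x)=O(\epsilon)$ wherever $\psi'\neq0$. Since $\chi\psi'\in[-\eta,1]$, the gradient $\nabla h$ stays within distance $O(\epsilon)$ of $I$. As $I$ is compact and $Y$ is open, Lemma \ref{lem:criterion} shows that $S$ is dynamically convex for small $\epsilon$.

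It remains to exhibit the Legendrian torus. At $x_0:=m/\langle b,m\rangle$ we have
\[
h(x_0)=1,\qquad\nabla h(x_0)=b+e=\langle b,m\rangle\nu.
\]
Let $\varphi=(\varphi_1,\dots,\varphi_n)\in(\R/\Z)^n$ be the angular coordinates on the torus $\mu^{-1}(x_0)\subset\p S$. On this torus, $\lambda=\langle m,d\varphi\rangle/\langle b,m\rangle$. Hence
\[
\Lambda:=\{\varphi\mid\langle m,\varphi\rangle=0\text{ in }\R/\Z\}
\]
is a Legendrian torus. By \eqref{eq:toric}, the Reeb flow on $\mu^{-1}(x_0)$ is $\varphi\mapsto\varphi+t\langle b,m\rangle\nu$. Since $\langle m,\nu\rangle=1$, a trajectory starting on $\Lambda$ is on $\Lambda$ at time $t$ exactly when $t\langle b,m\rangle\in\Z$. At these times it is back at its starting point, because $\nu\in\Z^n$. So $\Lambda$ has no Reeb chord with distinct endpoints. \qed

\end{document}
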